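\documentclass[11pt,twoside]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{conj}[lemma]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\p}{\mathcal{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tX}{\widetilde{X}}

\begin{document}

\title[Diagrammatic reducibility and coherence]{Diagrammatic reducibility, the I-test and coherence of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a presentation which satisfies the I-test of Barmak and Minian, or their extended test, defines a coherent group. This follows from a general theorem: in the fundamental group of a diagrammatically reducible $2$-complex, every subgroup of type $\FP_2$ over some field is finitely presented. We deduce Wise's coherence conjecture for diagrammatically reducible complexes and for complexes with collapsing non-positive immersions, and we give applications to Adian presentations and labeled oriented graphs.
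\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{coherent} if its finitely generated subgroups are finitely presented. Mapping tori of free group automorphisms \cite{FH} and one-relator groups \cite{JL} have this property, while the direct product of two nonabelian free groups does not. One of the main open problems on groups of dimension two is Wise's conjecture that the fundamental group of a $2$-complex with \emph{non-positive immersions} is coherent \cite{W2,W3}. Jaikin-Zapirain and Linton proved its homological version: the finitely generated subgroups of such a group are of type $\FP_2$ \cite{JL}. By the work of Bestvina and Brady, type $\FP_2$ is in general weaker than finite presentability \cite{BB}. The two properties are known to agree for subgroups of hyperbolic groups of cohomological dimension two \cite{Ger2}, and for subgroups of groups which act on a tree with coherent vertex stabilizers \cite[Theorem 1.3]{JL}. Other coherence results concern complexes with uniform negative immersions \cite{LW2}, one-relator products \cite{JLS} and virtually RFRS groups \cite{Fi,FS}.

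Many aspherical $2$-complexes have the stronger property of being \emph{diagrammatically reducible} (DR). This is the case for locally CAT(0) complexes and for those which pass Gersten's weight test \cite{Ger}. Barmak and Minian \cite{BM} found a criterion of a different nature, the I-test, which compares the occurrences of each generator by means of a homomorphism to $\R$. They also gave an extended test, in which $\R$ is replaced by an arbitrary poset. Their main theorem states that a presentation which passes either test is DR. Under related hypotheses, Barreto and Minian later obtained local indicability \cite{BaM1} and non-positive immersions \cite{BaM2}, the latter through the \emph{slim} complexes of Helfer and Wise \cite{HW}.

In this paper we strengthen the theorem of Barmak and Minian. If a presentation satisfies the extended test, then \emph{every finitely generated subgroup} of the presented group is the fundamental group of a finite DR complex (Theorem \ref{test}). In particular the group is coherent.

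The main step is a result on arbitrary DR complexes. We prove that a subgroup of type $\FP_2$ of the fundamental group of a DR complex $X$ is the fundamental group of a finite complex immersed in $X$ (Theorem \ref{main}). No hyperbolicity, splitting, residual property or orderability is assumed. Hanlon and Mart\'inez-Pedroza had obtained finite DR models for subgroups which are already known to be finitely presented \cite{HM}.

The proof begins with an immersed complex of minimal size, as do other approaches to coherence based on Stallings folds \cite{St,FH,LW2}. We choose it so that a certain covering space is acyclic, and then we have to show that a perfect kernel is trivial. For a subcomplex, it is well known that this is a problem on equations over groups (see \cite{Ho1}, and \cite{Iv} for a recent account). An immersion may identify $2$-cells, and then that theory does not apply. We use cohomology classes satisfying a finiteness condition to undo all but finitely many of the identifications, and we treat the remaining ones with a theorem of Howie. The construction is modeled on Howie's towers \cite{Ho1} and on a lemma of Adams \cite{ad}.

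In Section \ref{secadian} we apply the results to Adian presentations and labeled oriented graphs. In the last section we prove Wise's conjecture for DR complexes and for complexes with collapsing non-positive immersions (Theorem \ref{wise}). We do not prove the conjecture for the most general version of non-positive immersions. Remark \ref{open} explains what is missing.

\section{Finite presentability of subgroups}

Except when we speak of CW-complexes, all $2$-complexes and maps are combinatorial. Each $2$-cell is a polygon attached along a closed edge path, and a map identifies the polygon of a $2$-cell with that of its image. Thus, if two $2$-cells have the same image, their corners and sides correspond to each other. An \emph{immersion} is a locally injective map. The universal cover of a connected complex $X$ is denoted by $\tX$.

We fix a field $k$. Chains, cochains and homology have coefficients in $k$ unless otherwise stated. A group $H$ is of type $\FP_2(k)$ if the trivial $kH$-module $k$ has a projective resolution which is finitely generated in degrees at most $2$. Such a group is finitely generated. Type $\FP_2(\Z)$ implies type $\FP_2(k)$.

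We use diagrammatic reducibility through the following characterization \cite[Theorem 2.4]{CT}.

\begin{theorem}[Corson--Trace] \label{ct}
A connected $2$-complex $X$ is DR if and only if each finite subcomplex of $\tX$ collapses to a graph.
\end{theorem}

A weaker property will be enough for our arguments.

\begin{defi}
A connected $2$-complex $X$ is \emph{homotopically DR} if every finite connected complex which admits an immersion into $\tX$ is homotopy equivalent to a graph.
\end{defi}

In this case $H_2(\tX;\Z)=0$, so $X$ is aspherical.

\begin{lemma} \label{drhdr}
If $X$ is DR, every finite complex $L$ immersed in $\tX$ collapses to a graph. In particular $X$ is homotopically DR.
\end{lemma}
\begin{proof}
If $L$ has a $2$-cell, then by Theorem \ref{ct} some $2$-cell $\rho$ of its image has a free side, that is, a side which lies on an edge carrying no other side in the image. Take a $2$-cell of $L$ over $\rho$. Its corresponding side is free in $L$ by local injectivity. We collapse this cell and continue by induction.
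\end{proof}

\begin{example}
The dunce hat, which is the complex of $\langle x \mid xxx^{-1}\rangle$, is not DR. A finite connected complex immersed in it is either a graph or the whole dunce hat. Hence it is homotopically DR.
\end{example}

\begin{theorem} \label{main}
Let $X$ be a DR complex or, more generally, a homotopically DR complex. Let $H\le \pi_1(X)$ be a subgroup of type $\FP_2(k)$ for some field $k$. Then there is an immersion $Y\to X$ of a finite connected complex which maps $\pi_1(Y)$ isomorphically onto $H$. In particular $H$ is finitely presented. The complex $Y$ is aspherical, and it is DR if $X$ is.
\end{theorem}

The complex $X$ is not assumed to be finite or locally finite. The rest of this section is devoted to the proof.

Howie \cite{Ho1} proved that a finite system of equations over a locally indicable group can be solved in an overgroup if the rows of its exponent sum matrix are linearly independent. We need the following topological form of this result.

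\begin{theorem}[Howie] \label{howie}
Let $Z\subseteq V$ be connected CW-complexes of dimension at most $2$. If $\pi_1(Z)$ is locally indicable and $H_2(V,Z;k)=0$, then $\pi_1(Z)\to\pi_1(V)$ is injective.
\end{theorem}

To pass from one form to the other, contract a maximal tree of $V$ which extends one of $Z$. The $2$-cells outside $Z$ become equations over $\pi_1(Z)$, whose exponent sum matrix is the relative boundary matrix. Its rows are independent over $k$, and hence over $\Z$. An element in the kernel is killed by finitely many of these equations, so it is trivial.

\medskip

We will modify complexes in three ways. The first is \emph{folding} \cite{St}. If $Y\to X$ is not an immersion, then either two distinct oriented edges have the same origin and the same image, or two distinct $2$-cells have the same attaching path and the same image. A fold identifies such a pair. The map to $X$ factors through the quotient, and the quotient map is surjective on fundamental groups.

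The second is \emph{filling}. Let $\gamma$ be a closed edge path in a connected complex $Y$ whose image under $Y\to X$ is null-homotopic, and let $D\to X$ be a van Kampen diagram for this image. We join $D$ to $Y$ at the origin of $\gamma$ and fold the boundary path of $D$ onto $\gamma$, one edge at a time. This gives a factorization $Y\to Y'\to X$ such that $\pi_1(Y)\to\pi_1(Y')$ is onto and kills $\gamma$.

Call a map an \emph{almost isomorphism} if it is finite-to-one and all but finitely many cells of the target have exactly one preimage. A filling $Y\to Y'$ is an example. The chain map of an almost isomorphism has finite dimensional kernel and cokernel, and therefore so do the induced maps in homology.

The third operation separates cells. Let $q:A\to B$ be a surjective finite-to-one map, with $A$ connected, and let
$$M(q)=H_1(B)/q_*H_1(A).$$
A \emph{$q$-pair} is a pair $(a,b)$ of cells of $A$ with $q(a)=q(b)$. A path in $A$ from a point of $a$ to the corresponding point of $b$ projects to a loop in $B$. The class $d(a,b)\in M(q)$ of this loop depends neither on the point nor on the path. We have
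$$d(a,b)+d(b,c)=d(a,c) \qquad\text{and}\qquad d(a,b)=d(a',b')$$
whenever $a'$ and $b'$ are corresponding edges or vertices of $a$ and $b$.

The classes $d(a,b)$ span $M(q)$. Indeed, we can lift the edges of a closed path $\omega$ of $B$ one by one and join consecutive lifts by paths in $A$. The result is a closed path in $A$, so the class of $-\omega$ in $M(q)$ is a sum of classes $d(a,b)$.

\begin{defi}
Let $\F$ be a set of linear functionals on $M(q)$. The \emph{refinement} of $q$ by $\F$ is the quotient $B'$ of $A$ in which $a$ and $b$ are identified when $(a,b)$ is a $q$-pair and $F(d(a,b))=0$ for every $F\in\F$.
\end{defi}

By the two identities above, $B'$ is a well defined $2$-complex and $q$ factors as $A\to B'\to B$.

By an \emph{infinite chain} we mean a cellular chain with arbitrary support. Its boundary is defined if the complex is locally finite, and its image under a finite-to-one map is defined. Part (i) of the next result is a form of Adams' lemma on abelian coverings \cite{ad}.

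\begin{lemma} \label{refine}
Let $p:B'\to B$ be the map given by the refinement of $q$ by $\F$, and suppose that $H_2(B)=0$.
\begin{enumerate}
\item[(i)] $H_2(B')=0$.
\item[(ii)] Suppose also that $B'$ is locally finite and that, for each $F\in\F$, only finitely many $q$-pairs satisfy $F(d(a,b))\neq0$. If $z$ is an infinite $2$-chain of $B'$ with $\partial z=0$ and $p(z)=0$, then $z=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
A finite $2$-cycle $z$ of $B'$ satisfies $p(z)=0$, since $H_2(B)=0$. Let $z$ be either a finite $2$-cycle or a chain as in (ii). We show that $z=0$. The cells of $B'$ are oriented as their images.

Each $F\in\F$ is given by a $1$-cocycle $\alpha_F$ of $B$ whose pullback to $A$ is the coboundary of a function $u_F$ on the vertices. For a $q$-pair of vertices, $F(d(a,b))=u_F(b)-u_F(a)$. Hence $u_F$ descends to $B'$, where $\delta u_F=p^*\alpha_F$.

Let $c$ be a corner of a $2$-cell $\rho$ of $B$. For each $2$-cell $\sigma$ of $B'$ over $\rho$, denote by $\sigma_c$ its vertex at that corner. We claim that
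\begin{equation} \label{moments}
\sum_{p(\sigma)=\rho} z(\sigma)\,u_{F_1}(\sigma_c)\cdots u_{F_r}(\sigma_c)=0
\end{equation}
for all $\rho$ and $c$, all $r\geq0$ and all $F_1,\ldots,F_r\in\F$, repetitions being allowed. For $r=0$ this says that $p(z)=0$. Let $r\ge1$, assume the claim for fewer than $r$ functionals, and let $S(\rho)$ be the left hand side of (\ref{moments}).

If we change the corner $c$, then $u_{F_i}(\sigma_c)$ changes by the value of $\alpha_{F_i}$ on an arc of the boundary of $\rho$, which does not depend on $\sigma$. Expanding the product and using the inductive hypothesis, we see that $S(\rho)$ is independent of $c$.

The chain $S=\sum S(\rho)\rho$ is finite. This is clear if $z$ is finite. In case (ii), for all but finitely many $\rho$ the value $u_{F_1}(\sigma_c)$ is the same for every $\sigma$ over $\rho$, and then $S(\rho)=0$ by induction.

Let $e$ be an oriented edge of $B$. For each side of a $2$-cell $\rho$ lying on $e$, compute $S(\rho)$ at the end of that side which corresponds to the origin of $e$. Grouping the terms according to the edges $e'$ over $e$, with origins $o(e')$, we obtain
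$$(\partial S)(e)=\sum_{p(e')=e}u_{F_1}(o(e'))\cdots u_{F_r}(o(e'))\,(\partial z)(e')=0.$$
All these sums have finitely many nonzero terms. Thus $S$ is a finite $2$-cycle of $B$, and $S=0$. This proves the claim.

Fix $\rho$ and $c$. By the definition of $B'$, the functions $\sigma\mapsto u_F(\sigma_c)$ separate the finitely many $2$-cells over $\rho$. Therefore every function on this finite set is a polynomial in them, and (\ref{moments}) implies that $z(\sigma)=0$ for every $\sigma$ over $\rho$.
\end{proof}

Replacing $X$ by a covering space, we assume from now on that $H=\pi_1(X)$. In the next three lemmas we only use that $X$ is an aspherical $2$-complex and that $H$ is of type $\FP_2(k)$.

A \emph{model} is a finite connected complex $Y$ with a map $Y\to X$ which is surjective on fundamental groups. We write $\widehat Y=Y\times_X\tX$. This is a connected, locally finite complex on which $H$ acts freely, and $\widehat Y\to\tX$ is equivariant and finite-to-one.

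\begin{defi}
A $k$-linear functional $F$ on a $kH$-module $M$ is \emph{finite} if, for each $x\in M$, there are only finitely many $h\in H$ with $F(hx)\neq0$. A model $Y$ is \emph{saturated} if the only finite functional on $H_1(\widehat Y)$ is zero.
\end{defi}

Translates of a finite functional by elements of $H$ are finite, and so are its pullbacks under module homomorphisms.

\begin{lemma} \label{tower}
There exist a saturated model $Y\to X$ which is an immersion, and a factorization
$$\widehat Y=Z=Z_n\to Z_{n-1}\to\cdots\to Z_0\subseteq\tX$$
into equivariant maps, such that $Z_0$ is the image of $Z$ and each $Z_{j+1}$ is the refinement of $q_j:Z\to Z_j$ by the set of all finite functionals on $M(q_j)$.
\end{lemma}
\begin{proof}
Since $H$ is finitely generated, some finite subgraph $\Gamma\subseteq X$ is a model. Let $N$ be the kernel of $\pi_1(\Gamma)\to H$. By Schanuel's lemma and the hypothesis on $H$, the $kH$-module $H_1(\widehat\Gamma)=N^{ab}\otimes k$ is finitely generated. Fill finitely many loops in $N$ which generate it. We obtain a model whose $H$-covering has trivial first homology, so saturated models exist.

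Let $Y$ be a saturated model with the least number of cells, and let $Z=\widehat Y$. A fold $Y\to Y'$ would induce a surjection $H_1(\widehat Y)\to H_1(\widehat{Y'})$, so $Y'$ would be a smaller saturated model. Hence $Y\to X$ is an immersion.

Define $Z_0,Z_1,\ldots$ as in the statement. The relation which defines each refinement is $H$-invariant. Thus $Y_j=Z_j/H$ is a model, it is a quotient of $Y$, and $\widehat{Y_j}=Z_j$. The number of cells of $Y_j$ is non-decreasing and bounded, so $Z_{n+1}=Z_n$ for some $n$. Then every finite functional on $M(q_n)$ vanishes on all the classes $d(a,b)$, and is therefore zero.

A finite functional on $H_1(Z_n)$ vanishes on the image of $H_1(Z)$, because $Y$ is saturated. So it descends to a finite functional on $M(q_n)$, and it is zero. Thus $Y_n$ is saturated, and $Y_n=Y$ by minimality.
\end{proof}

We keep this notation, and denote the immersion $Z\to\tX$ by $f$.

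\begin{lemma} \label{acyclic}
$H_1(Z)=H_2(Z)=0$.
\end{lemma}
\begin{proof}
Since $Z_0\subseteq\tX$, we have $H_2(Z_0)=0$. By Lemma \ref{refine}(i), $H_2(Z_j)=0$ for every $j$.

There are finitely many $H$-orbits of $q_j$-pairs, and $d(ha,hb)=h\,d(a,b)$. So a finite functional on $M(q_j)$ is nonzero on $d(a,b)$ for only finitely many pairs, and Lemma \ref{refine}(ii) applies to each map $Z_{j+1}\to Z_j$. Let $z$ be an infinite $2$-chain of $Z$ with $\partial z=0$ and $f(z)=0$. Its images in $Z_0,Z_1,\ldots,Z_n$ vanish successively, so $z=0$.

Denote by $C^i_c$ the finitely supported cochains. The space of infinite $2$-chains of $Z$ is the dual of $C_c^2(Z)$. We have just shown that no nonzero element of this dual annihilates the image of
$$C^1_c(Z)\oplus C^2_c(\tX)\to C^2_c(Z),\qquad(\alpha,\beta)\mapsto\delta\alpha+f^*\beta.$$
Hence this map is onto. Write the characteristic function of each $2$-cell $\sigma$ of $Z$ as $\delta\alpha_\sigma+f^*\beta_\sigma$, making the choice for one cell in each orbit and extending it equivariantly. Define
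$$r:C_1(Z)\oplus C_2(\tX)\to C_2(Z),\qquad r(x,y)=\sum_\sigma\big(\alpha_\sigma(x)+\beta_\sigma(y)\big)\sigma.$$
The sum is finite, because $H$ acts freely and $Z$ has finitely many orbits of cells. The map $r$ is $kH$-linear, and $r(\partial z,f(z))=z$ for every $z\in C_2(Z)$.

For a $1$-cycle $x$ of $Z$, let $y(x)$ be the unique $2$-chain of $\tX$ with boundary $f(x)$, and put
$$T(x)=x-\partial r(x,y(x))\in C_1(Z).$$
If $x=\partial z$, then $y(x)=f(z)$ and $T(x)=0$. So $T$ induces a $kH$-homomorphism $H_1(Z)\to C_1(Z)$. The coefficient of a given edge in $T(x)$ is then a finite functional on $H_1(Z)$. Since $Y$ is saturated, $T=0$, and every $1$-cycle is a boundary.
\end{proof}

\begin{lemma} \label{almost}
For every closed edge path $\gamma$ in $Z$ there is an almost isomorphism $g:Z\to B$ such that $B$ is connected, $H_2(B)=0$ and $g(\gamma)$ is null-homotopic.
\end{lemma}
\begin{proof}
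Fill $\gamma$ with respect to $f$, obtaining a factorization $Z\to A\to\tX$. The first map is an almost isomorphism, so $H_1(A)$ is finite dimensional by Lemma \ref{acyclic}. The second map is finite-to-one.

For $0\le j\le n$ we construct a surjective finite-to-one map $t_j:A\to B_j$ such that $H_2(B_j)=0$ and the composite $Z\to A\to B_j$ equals $g_jq_j$ for an almost isomorphism $g_j:Z_j\to B_j$. Then $B=B_n$ has the required properties.

Let $B_0$ be the image of $A$ in $\tX$ and let $g_0$ be the inclusion. Suppose that $B_j$ has been constructed, with $j<n$. Since $H_1(Z)=0$, we have $M(q_j)=H_1(Z_j)$. The composite
$$\theta:H_1(Z_j)\to H_1(B_j)\to M(t_j)$$
has finite dimensional kernel $\Lambda$, because both maps do. It sends the class of a $q_j$-pair to the class of the corresponding $t_j$-pair. Let $\F$ be the set of functionals $F$ on $M(t_j)$ such that $F\theta$ is finite, and let $B_{j+1}$ be the refinement of $t_j$ by $\F$. By Lemma \ref{refine}(i), $H_2(B_{j+1})=0$.

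The functionals $F\theta$, for $F\in\F$, are exactly the finite functionals on $H_1(Z_j)$ which vanish on $\Lambda$. In particular, cells of $Z$ which are identified in $Z_{j+1}$ are also identified in $B_{j+1}$. This defines $g_{j+1}$. Its image contains all but finitely many cells of $B_{j+1}$.

It remains to check that only finitely many pairs of cells of $Z$ are identified in $B_{j+1}$ but not in $Z_{j+1}$. Those which are not $q_j$-pairs are identified in $B_j$ but not in $Z_j$, so they are finite in number by induction. The others lie in finitely many $H$-orbits, and we consider one orbit at a time. Let $(a,b)$ be a $q_j$-pair which is not identified in $Z_{j+1}$. There is a finite functional $\Phi$ on $H_1(Z_j)$ with $\Phi(d(a,b))\neq0$. For $h\in H$, the finite functional $\Phi_h(x)=\Phi(h^{-1}x)$ is nonzero on $d(ha,hb)$. Since $\Phi$ is finite and $\Lambda$ has a finite basis, $\Phi_h$ vanishes on $\Lambda$ for all but finitely many $h$. For those $h$, the cells $ha$ and $hb$ are not identified in $B_{j+1}$.
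\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The kernel of $\pi_1(Y)\to H$ is $\pi_1(Z)$. We show that it is trivial.

Since $f$ is an immersion and $X$ is homotopically DR, every finite subcomplex of $Z$ is homotopy equivalent to a graph. It follows that $\pi_1(Z)$ is locally indicable. Indeed, suppose that finitely many loops generate a subgroup with finite abelianization. This is witnessed by finitely many relations, which already hold in a finite connected subcomplex. There the loops generate a subgroup of a free group with finite abelianization, so they are null-homotopic.

Let $\gamma$ be a closed edge path in $Z$, and let $g:Z\to B$ be as in Lemma \ref{almost}. Take a finite subcomplex $E\subseteq B$ containing every cell which does not have exactly one preimage, and let $L=g^{-1}(E)$. Then $L$ is finite, and $g$ maps the cells outside $L$ bijectively onto the cells outside $E$. So $B$ is the pushout of $Z\supseteq L\to E$.

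Choose a graph $\Gamma$, possibly disconnected, and a cellular homotopy equivalence $s:\Gamma\to L$. The double mapping cylinder
$$V=Z\cup_s(\Gamma\times[0,1])\cup_{gs}E$$
is a CW-complex of dimension at most $2$ which contains $Z$. Since $L\subseteq Z$ is a cofibration, the natural map $V\to B$ is a homotopy equivalence, and it restricts to $g$ on $Z$. Thus $V$ is connected, $H_2(V)=0$ and $\gamma$ is null-homotopic in $V$. As $H_1(Z)=0$, we get $H_2(V,Z)=0$. By Theorem \ref{howie}, $\gamma$ is null-homotopic in $Z$.

Therefore $\pi_1(Y)\to H$ is an isomorphism and $Z$ is the universal cover of $Y$. Since $Z$ is immersed in $\tX$, the complex $Y$ is homotopically DR, and hence aspherical. If $X$ is DR, then so is $Y$, by Lemma \ref{drhdr} and Theorem \ref{ct}.
\end{proof}

\begin{remark}
The theorem applies to every locally CAT(0) $2$-complex, since these are DR (see \cite{Ger,HM}). This case does not extend to dimension $3$: there are $3$-dimensional right-angled Artin groups with subgroups of type $\FP_2$ which are not finitely presented \cite{BB}. By Theorem \ref{main}, those subgroups do not embed in the fundamental group of any DR complex.
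\end{remark}

\section{The I-test and coherence}

Let $\p=\langle x_1,\ldots,x_n\mid r_1,\ldots,r_m\rangle$ be a presentation of a group $G$, and let $K_\p$ be its standard complex. The relators need not be reduced. We recall the extended test of \cite[Section 6]{BM} in terms of the cells of $\widetilde K_\p$.

\begin{defi}[Barmak--Minian] \label{deftest}
The presentation $\p$ satisfies the \emph{extended test} if there exist a map $\varphi$ from the $2$-cells of $\widetilde K_\p$ to a poset, and a $G$-equivariant choice of a side of each $2$-cell $\rho$, lying on an edge $e(\rho)$, such that
\begin{enumerate}
\item $\varphi(\rho)\le\varphi(\rho')$ implies $\varphi(g\rho)\le\varphi(g\rho')$ for every $g\in G$, and
\item every side which lies on $e(\rho)$, other than the chosen side of $\rho$, belongs to a $2$-cell $\rho'$ with $\varphi(\rho')<\varphi(\rho)$.
\end{enumerate}
\end{defi}

In the notation of \cite{BM}, the $2$-cells are indexed by $G\times\{1,\ldots,m\}$, and an occurrence of $x_i$ in position $l$ of $r_j$ gives a side of the cell $(g\,s(l,r_j),j)$ on the edge $e^1_{i,g}$. So condition (2) is the inequality required there. The I-test is the case in which $\varphi(g,j)=(\psi(g),j)$ for a homomorphism $\psi:G\to\R$, with the lexicographic order given by some ordering of the relators.

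Whenever we speak of non-positive immersions or of slim complexes, the attaching paths are assumed to be cyclically reduced. A complex $X$ has \emph{non-positive immersions} if each finite connected complex $Y$ immersed in $X$ either satisfies $\chi(Y)\le0$ or is simply connected. In this case $\pi_1(X)$ is locally indicable \cite{W3}. The following result is \cite[Theorem 1.2]{JL}.

\begin{theorem}[Jaikin-Zapirain--Linton] \label{jl}
Let $G$ be the fundamental group of a $2$-complex with non-positive immersions, or a locally indicable group of cohomological dimension two with $b_2^{(2)}(G)=0$. Then every finitely generated subgroup of $G$ is of type $\FP_2(\Z)$.
\end{theorem}

Following \cite{HW}, a complex $X$ is \emph{slim} if the edges of $\tX$ carry a $\pi_1(X)$-invariant preorder $\preceq$ with two properties. First, the boundary of each $2$-cell $\rho$ has a unique strictly maximal edge $e(\rho)$, which it traverses exactly once. Here an edge $e$ of the boundary is strictly maximal if no other edge $e'$ of the boundary satisfies $e\preceq e'$. Second, if $e(\rho)$ lies in the boundary of another $2$-cell $\rho'$, then $e(\rho)\prec e(\rho')$. Helfer and Wise proved that slim complexes have non-positive immersions \cite[Corollary 5.6]{HW}.

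\begin{cor} \label{slim}
The fundamental group of a slim complex is coherent.
\end{cor}
\begin{proof}
In a finite $2$-dimensional subcomplex of the universal cover, take a $2$-cell $\rho$ with $e(\rho)$ maximal. Then $e(\rho)$ is a free edge. Hence a slim complex is DR, and Theorems \ref{jl} and \ref{main} apply.
\end{proof}

\begin{theorem} \label{test}
Let $\p$ be a presentation of a group $G$ which satisfies the I-test or the extended test. Then every finitely generated subgroup of $G$ is the fundamental group of a finite DR complex immersed in $K_\p$. Moreover, $G$ is coherent and locally indicable.
\end{theorem}
\begin{proof}
The complex $K_\p$ is DR by \cite{BM}: in a finite subcomplex of $\widetilde K_\p$, the chosen side of a $2$-cell with $\varphi$ minimal is free. By Theorems \ref{main} and \ref{jl}, it suffices to show that $G$ is the fundamental group of a slim complex.

By condition (2), the boundary of $\rho$ traverses $e(\rho)$ only once. So the chosen sides survive when the relators are cyclically reduced. The reduction does not change the Cayley graph and only removes sides, so the reduced presentation still satisfies the test. We may then assume that the relators are cyclically reduced.

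Let $\preceq$ be the preorder on the edges of $\widetilde K_\p$ generated by the relations $e\preceq e(\rho)$, for $e$ in the boundary of $\rho$. It is $G$-invariant. If $e(\rho)$ lies in the boundary of $\rho'\neq\rho$, then $\varphi(\rho')<\varphi(\rho)$. It follows that different $2$-cells have different edges $e(\rho)$. It also follows that $\preceq$ is antisymmetric, since $\varphi$ would strictly decrease along a nontrivial closed chain of generating relations. Thus $e(\rho)$ is the greatest edge in the boundary of $\rho$, and both properties in the definition of a slim complex hold.
\end{proof}

\begin{remark}
Coherence does not follow from the conclusion of \cite{BM} alone. The standard presentation of $F_2\times F_2$ is DR, and this group is not coherent.

For the I-test itself there is another route to coherence. The kernel of $\psi$ is locally free, and one can combine Theorem \ref{jl} with the criterion for actions on trees of \cite[Theorem 1.3]{JL}. The extended test supplies no such actions, even when $\varphi$ comes from a homomorphism to a left-orderable group. The same is true of a slim structure.
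\end{remark}

\begin{example}
The presentation
$$\langle x,y,z\mid xzx^{-1}yzy^{-1}z^{-1}y^{-1},\ xy^{-1}x^{-1}y^{-1}xy\rangle$$
fails the I-test, but it passes the extended test by means of the Dehornoy ordering of the braid group $B_4$ \cite[Section 6]{BM}. By Theorem \ref{test}, it defines a coherent group.
\end{example}

\section{Adian presentations and LOGs} \label{secadian}

An \emph{Adian presentation} has relations $U_j=V_j$, where $U_j$ and $V_j$ are nonempty positive words. Its \emph{left graph} has, for each relation, an edge joining the first letters of $U_j$ and $V_j$. Its \emph{right graph} is defined in the same way with the last letters. A labeled oriented graph (LOG) determines an Adian presentation, with a relation $xz=zy$ for each edge from $x$ to $y$ labeled by $z$.

\begin{cor}
The group defined by a finite Adian presentation is coherent in each of the following cases.
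\begin{enumerate}
\item[(i)] The left and right graphs are both forests.
\item[(ii)] The words $U_j$ and $V_j$ have the same length for every $j$, and one of the two graphs is a forest or, more generally, is discretizable in the sense of \cite[Section 4]{BM}.
\item[(iii)] The presentation comes from a LOG which is weakly deforestable in the sense of \cite[Section 6]{BM}.
\end{enumerate}
\end{cor}
\begin{proof}
In case (i) the standard complex is DR \cite[Proposition 4.12]{Ger} and has non-positive immersions \cite[Theorem 11.4]{W1}, so Theorems \ref{jl} and \ref{main} apply. Barmak and Minian show, in the sections quoted, that the presentations in (ii) satisfy the I-test and that those in (iii) satisfy the extended test. These cases follow from Theorem \ref{test}.
\end{proof}

\begin{remark}
Barreto and Minian \cite{BaM2} prove that the complexes of weakly concatenable generalized Wirtinger presentations are slim. By Corollary \ref{slim}, the groups which they present are coherent.
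\end{remark}

\section{Wise's coherence conjecture}

The following statement appears in \cite[Conjecture 12.11]{W2} and \cite[Conjecture 1.10]{W3}.

\begin{conj}[Wise] \label{conjwise}
If a finite connected $2$-complex has non-positive immersions, its fundamental group is coherent.
\end{conj}

There are several versions of the hypothesis. They differ in what is required of a finite connected immersed complex $Y$ with $\chi(Y)>0$. In the \emph{contracting} version $Y$ must be contractible, and in the \emph{collapsing} version it must collapse to a point.

We also consider an intermediate version, based on the Nielsen reductions of Louder and Wilton \cite{LW}. Call $Y$ \emph{Nielsen trivial} if the attaching paths of its $2$-cells represent, up to conjugation of each one, a basis of the free group $\pi_1(Y^{(1)})$. A collapsible complex is Nielsen trivial, because an elementary expansion by a $2$-cell adds its attaching path as a new free generator.

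\begin{prop} \label{nielsen}
Let $X$ be a connected $2$-complex. If every finite simply connected complex immersed in $X$ is Nielsen trivial, then $X$ is homotopically DR.
\end{prop}
\begin{proof}
Let $L\to\tX$ be an immersion of a finite connected complex. Fill a finite set of loops generating $\pi_1(L)$, and fold as long as possible. We obtain a factorization $L\to Y\to\tX$, where $Y$ is finite and simply connected and $Y\to\tX$ is an immersion. Then $L\to Y$ is also an immersion, and $Y$ is Nielsen trivial. So there is a homotopy equivalence from $Y^{(1)}$ to a wedge of circles $R$ which takes the attaching paths, up to free homotopy, to the different circles.

Let $\overline R\to R$ be the covering which corresponds to the subgroup $\pi_1(L^{(1)})$, and let $\overline Y$ be its pullback to $Y^{(1)}$. The graph $L^{(1)}$ embeds in $\overline Y$ as a deformation retract \cite{St}. Since $L\to Y$ is an immersion, the $2$-cells of $L$ are attached along pairwise different closed lifts of the attaching paths of $Y$. By homotopy lifting, these correspond to pairwise different closed lifts of the circles of $R$, that is, to different edges of $\overline R$ which are loops. Hence $L$ is homotopy equivalent to $\overline R$ with one disc attached along each of these edges, and this space is homotopy equivalent to a graph.
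\end{proof}

\begin{theorem} \label{wise}
Let $X$ be a connected $2$-complex. Then $\pi_1(X)$ is coherent in each of the following cases.
\begin{enumerate}
\item[(i)] $X$ is DR and has non-positive immersions.
\item[(ii)] $X$ has collapsing non-positive immersions or, more generally, it has non-positive immersions and its finite simply connected immersed complexes are Nielsen trivial.
\item[(iii)] $X$ is DR, and $\pi_1(X)$ is locally indicable with $b_2^{(2)}(\pi_1(X))=0$.
\end{enumerate}
In each case, every finitely generated subgroup has a finite classifying space of dimension at most $2$.
\end{theorem}
\begin{proof}
The complex $X$ is homotopically DR, by Lemma \ref{drhdr} or Proposition \ref{nielsen}. In particular $\pi_1(X)$ is free or has cohomological dimension two. Its finitely generated subgroups are of type $\FP_2(\Z)$, by Theorem \ref{jl}. The result follows from Theorem \ref{main}.
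\end{proof}

\begin{remark} \label{open}
Theorem \ref{wise} does not cover Conjecture \ref{conjwise} in full. For instance, the complex of $\langle a,b\mid b,\ bab^{-1}a^{-2}\rangle$ has contracting non-positive immersions \cite{BlM}, but it is not homotopically DR, since it is simply connected and contains the complex of a Baumslag--Solitar group.

The full conjecture would follow if Theorem \ref{main} held for every aspherical $2$-complex. We have not been able to prove or disprove this. It would also show that the groups of \cite{BB} which have cohomological dimension two, are of type $\FP_2$ and are not finitely presented are all counterexamples to the Eilenberg--Ganea conjecture. (A counterexample to that conjecture has recently been announced \cite{OAI}.)

Lemmas \ref{tower}, \ref{acyclic} and \ref{almost} do hold for every aspherical $2$-complex. The stronger hypothesis enters only in the last step, where it gives the local indicability of $\pi_1(Z)$ and allows us to replace the finite complex $L$ by a graph. Without this replacement the double mapping cylinder has $3$-cells, and Theorem \ref{howie} does not apply.
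\end{remark}

\end{document}
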